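\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Bb}{\bar{B}}
\newcommand{\pb}{\bar{\psi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\inner}[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{curl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Stability of a magnetic X-point]{Nonlinear stability of a magnetic X-point for the viscous, non-resistive MHD equations}
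\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The magnetic field with flux function $\cos x_1\cos x_2$ is an equilibrium with a hyperbolic null, or X-point, at the centre of the square $(0,\pi)^2$. We prove that it is asymptotically stable for the viscous, non-resistive magnetohydrodynamics (MHD) equations with free-slip walls, under all small velocity perturbations and all small area-preserving displacements of the field. Solutions are global and relax in $H^s$ for $s$ slightly larger than $1$. For more regular data the current converges uniformly, so no current sheet forms. The same holds for the model without inertia. The proof rests on a uniform resolvent estimate, obtained from a commutator bound with a small constant; we show that this estimate is false at $s=2$.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behaviour of the two-dimensional viscous, non-resistive MHD equations
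\begin{subequations}\label{MHD}
\begin{align}
\partial_t u+(u\cdot\nabla)u-\nu\Delta u+\nabla p&=(B\cdot\nabla)B,\\
\partial_t B+(u\cdot\nabla)B&=(B\cdot\nabla)u,\\
\Div u=\Div B&=0,
\end{align}
\end{subequations}
with $\nu>0$, in the square $\Omega=(0,\pi)^2$, near the equilibrium $u=0$,
\[
\Bb=\nabla^\perp\pb=(\cos x_1\sin x_2,\,-\sin x_1\cos x_2),\qquad \pb=\cos x_1\cos x_2 .
\]
This field has an X-point at the centre of $\Omega$. The walls are impermeable and free-slip, and the field meets them at right angles:
\[
u\cdot n=0,\qquad \Curl u=0,\qquad B\times n=0\qquad\text{on }\partial\Omega .
\]

As usual, we impose these conditions by reflection across the walls. Let $\T^2=(\mathbb{R}/2\pi\mathbb{Z})^2$, let $R_j$ be the reflection that changes the sign of $x_j$, and let $\Ss$ be the space of vector fields on $\T^2$ with $w\circ R_j=R_jw$ for $j=1,2$. A solution in $\Omega$ is a solution on $\T^2$ with $u\in\Ss$ and $B\circ R_j=-R_jB$. We write $\Lambda=(1-\Delta)^{1/2}$, $\norm{w}_r=\norm{\Lambda^rw}_{L^2(\T^2)}$ and $\norm{w}=\norm{w}_0$.

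The field is frozen into the fluid, so it can only be expected to return to $\Bb$ if it starts as a rearrangement of $\Bb$. We therefore take
\begin{equation}\label{data}
B_0=\big((\Bb\cdot\nabla)\Phi\big)\circ\Phi^{-1},\qquad \Phi=\id+\zeta_0,\qquad \zeta_0\in\Ss,\qquad\det\nabla\Phi=1 .
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
There exists $s_0=s_0(\nu)>1$ such that for each $1<s\le s_0$ there are constants $\eps_0,C>0$ with the following property. Let $u_0\in\Ss$ be divergence-free, let $B_0$ be given by \eqref{data}, and suppose that $\eps:=\norm{\zeta_0}_{s+1}+\norm{u_0}_s\le\eps_0$. Then \eqref{MHD} has a unique global solution with $u,B\in C([0,\infty);H^s)$ and $u\in L^2_{\mathrm{loc}}([0,\infty);H^{s+1})$, and
\begin{equation}\label{decay}
\norm{u(t)}_s+\norm{B(t)-\Bb}_s\le \frac{C\eps}{(1+t)^{1/2}},\qquad
\int_0^\infty\norm{\nabla u}_{L^\infty}\,\rd t\le C\eps .
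\end{equation}
If also $\eps':=\norm{\zeta_0}_{s+2}+\norm{u_0}_{s+1}\le\eps_0$, then
\begin{equation}\label{current}
\norm{\nabla B(t)-\nabla\Bb}_{L^\infty}\le C\eps'(1+t)^{-(s-1)/4}.
\end{equation}
\end{thm}

No symmetry is assumed inside $\Omega$. The perturbation may move the null, drive a current through it, and change the angle between its separatrices. The case $\Phi=\id$ covers an arbitrary small velocity disturbance of the equilibrium.

X-points are the classical sites of current sheet formation. \cite{Dungey} argued that the Lorentz force amplifies a small closing of the separatrices, and \cite{Syrovatskii} described the sheets into which an X-point may collapse. Such sheets are also expected in the magnetic relaxation scheme of \cite{Moffatt}, which seeks steady Euler flows as long-time limits of \eqref{MHD}. \cite{Klapper} gave constraints on collapse in finite time in the ideal incompressible case. The computations of \cite{CL} and \cite{PC} show singular currents developing at nulls that are subjected to a flux imbalance or to external driving.

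This leaves the question of whether an X-point can be stable at all, or whether a small disturbance that respects the topology of the field is enough to make it collapse. Theorem~\ref{thm:main} answers the question for $\Bb$: there is no collapse, in finite or in infinite time.

On the analytical side, local existence in $H^s(\mathbb{R}^n)$ for $s>n/2$ is due to \cite{FMRR}, and global existence for general data is not known. Most global results concern perturbations of a constant field. See \cite{LXZ}, \cite{RWXZ} and \cite{AZ} for the whole space, \cite{TW} for a slab, and \cite{PZZ} and \cite{CZZ} for the torus, under parity and Diophantine conditions respectively.

Less is known for non-constant fields. \cite{QZ} treated the circular field $(x_2,-x_1)$. Shear fields were treated by \cite{CHZ} on $\T\times\mathbb{R}$, and on $\T^2$, when the field does not vanish, in \cite{Shear}. \cite{CiL} obtained relaxing solutions in three dimensions by a stable manifold method, and relaxation for modified equations was studied by \cite{BFV} and \cite{CP}. To our knowledge, Theorem~\ref{thm:main} is the first nonlinear stability result for \eqref{MHD} near an equilibrium with a hyperbolic null.

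To explain the difficulty, let $D=\Bb\cdot\nabla$. Then $D\Bb=\nabla\bar p$ with $\bar p=\frac14(\cos2x_1+\cos2x_2)$. Let $\PP$ be the Leray projector, and put
\[
M=\nabla^2\bar p=-\operatorname{diag}(\cos2x_1,\cos2x_2),\qquad Q=\PP(-D^2+M).
\]
The linearised equation for the displacement $z$ of the fluid is
\[
z_{tt}-\nu\Delta z_t+Qz=0 .
\]
The operator $Q$ controls derivatives only along field lines, so decay costs regularity. For constant fields the usual remedy is to work in $H^N$ with $N$ large, using the fact that derivatives commute with $D$. At an X-point, however, the flow of $\Bb$ separates points exponentially. Commuting $r$ derivatives with $D$ produces an error of size $r$ that competes directly with the coercivity of $Q$.

We get around this by commuting only a small fraction of a derivative at the level where coercivity is used. The error is then small enough to absorb, and viscosity supplies two further derivatives. This puts $\nabla z$ in $H^{1+\kappa}$ for a small $\kappa>0$, which in two dimensions is just enough to control the nonlinear terms. The gain is in the spirit of the self-improving estimates of \cite{Meyers}. Writing $\HH^r$ for the (complex) divergence-free fields in $\Ss\cap H^r$, the precise statement is as follows.

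\begin{thm}\label{thm:res}
There are $\delta>0$, $\kappa_0\in(0,\frac12]$ and $C$, depending only on $\nu$, such that the following holds for $0\le\kappa\le\kappa_0$ and for $\lambda\ne0$ with $|\arg\lambda|\le\frac\pi2+\delta$. For each $f\in\HH^\kappa$ the equation
\begin{equation}\label{reseq}
\lambda^2z-\nu\lambda\Delta z+Qz=f
\end{equation}
has a unique solution $z=\RR(\lambda)f\in\HH^{\kappa+2}$, and
\begin{equation}\label{res1}
(1+|\lambda|^2)\norm{z}_\kappa+|\lambda|\norm{z}_{\kappa+2}\le C\norm{f}_\kappa .
\end{equation}
If $f\in\HH^{\kappa+1}$, then also
\begin{equation}\label{res2}
|\lambda|^2\norm{z}_{\kappa+1}+|\lambda|\norm{z}_{\kappa+3}\le C\norm{f}_{\kappa+1}+C|\lambda|^{-1/2}\norm{f}_\kappa .
\end{equation}
\end{thm}

Section~\ref{sec:res} is devoted to Theorem~\ref{thm:res}. From it we deduce Theorem~\ref{thm:main}, with $s=1+\kappa$, in Section~\ref{sec:main}, and the corresponding result for the model without inertia in Section~\ref{sec:stokes}. Appendix~\ref{app} shows that \eqref{res1} is false for $\kappa=1$, so the need for low regularity in Theorem~\ref{thm:res} is real.

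\section{Resolvent estimates}\label{sec:res}

Fields in $\Ss$ have zero mean, so $\norm{w}\le\norm{\nabla w}$ for $w\in\Ss$. The operator $D$ is skew-symmetric, and $D^2$, $M$, $\PP$ and $\Lambda$ preserve $\Ss$. For $w\in\HH^1$ put
\[
W(w)=\norm{Dw}^2+\inner{Mw}{w},\qquad \norm{w}_V^2=\norm{w}^2+\norm{Dw}^2 .
\]
The form $W$ is the second variation of the magnetic energy. Our first step is to verify the energy principle of \cite{BFKK} in its strict form.

\begin{prop}\label{prop:coer}
There is $c>0$ such that $W(w)\ge c\norm{w}_V^2$ for all $w\in\HH^1$.
\end{prop}

\begin{proof}
We may assume that $w$ is real and smooth. Since $\norm{Dw}^2\le W(w)+\norm{w}^2$, it suffices to bound $\norm{w}$.

Let $h=\sin x_1$. Then $Dh=\cos^2x_1\sin x_2$ and $D^2h=-h\cos^2x_1(1+\sin^2x_2)$, so that
\[
-D^2h-h\cos2x_1=(1-\pb^2)h .
\]
As $w_1$ is odd in $x_1$, we can write $w_1=hg$ with $g$ smooth. Using the identity $|D(hg)|^2=h^2|Dg|^2+Dh\,D(hg^2)$ and integrating by parts,
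\[
\int\big(|Dw_1|^2-w_1^2\cos2x_1\big)=\int h^2|Dg|^2+\int(1-\pb^2)w_1^2 .
\]
The same computation applies to $w_2$ with $h=\sin x_2$. Hence
\begin{equation}\label{ground}
W(w)\ge\int(1-\pb^2)|w|^2 .
\end{equation}
This bounds $w$ outside the set $U=\{|\pb|>\frac12\}$, whose components surround the elliptic nulls at the corners of $\Omega$.

To treat $U$, write $w=\nabla^\perp\chi$ with $\chi$ odd in each variable, and let $\varphi=D\chi=-w\cdot\nabla\pb$. With $A=\nabla\Bb$, the field $b=\nabla^\perp\varphi$ equals $Dw-Aw$. Differentiating $D\Bb=\nabla\bar p$ gives $DA+A^2=M$. Therefore
\begin{align*}
D^2w-Mw&=(\Bb\cdot\nabla)b+(b\cdot\nabla)\Bb\\
&=\nabla(\Bb\cdot b)-(\Delta\varphi)\nabla\pb-(\Delta\pb)\nabla\varphi .
\end{align*}
Since $\Delta\pb=-2\pb$, this gives
\begin{equation}\label{Qform}
Qw=\PP\big((\Delta\varphi+2\varphi)\nabla\pb\big),\qquad W(w)=\norm{\nabla\varphi}^2-2\norm{\varphi}^2 .
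\end{equation}
Now $|\nabla\pb|^2\le1-\pb^2$, so \eqref{ground} gives $\norm{\varphi}^2\le W(w)$. Then \eqref{Qform} gives $\norm{\nabla\varphi}^2\le3W(w)$.

Let $\Theta_\tau$ be the flow of $\Bb$. Along an orbit, $\dot x_1^2=1-\pb^2-\sin^2x_1$. So the orbits in $\overline U$ are closed, with period
\[
P=4\int_0^{\pi/2}\big(1-(1-\pb^2)\sin^2\theta\big)^{-1/2}\,\rd\theta ,
\]
which is a smooth function on $\overline U$. The reflection $R_1$ maps each of these orbits to itself, reversing time, and it changes the sign of $\chi$. Hence $\chi$ has zero time average on each orbit, and an integration by parts yields
\[
\chi(x)=P(x)\int_0^1\sigma\,\varphi\big(\Theta_{\sigma P(x)}(x)\big)\,\rd\sigma,\qquad x\in U .
\]
The maps $x\mapsto\Theta_{\sigma P(x)}(x)$ are diffeomorphisms of $\overline U$, with inverses $x\mapsto\Theta_{-\sigma P(x)}(x)$, and both families are bounded in $C^1$. So
\[
\norm{w}_{L^2(U)}^2\le\norm{\chi}_{H^1(U)}^2\le C\norm{\varphi}_1^2\le CW(w).
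\]
Together with \eqref{ground}, this proves the proposition.
\end{proof}

Next comes a commutator estimate of the type introduced by \cite{KP}. What matters here is that its constant vanishes with $r$. Let $D_r=\Lambda^rD\Lambda^{-r}$ and $M_r=\Lambda^rM\Lambda^{-r}$.

\begin{lemma}\label{lem:comm}
For $|r|\le4$ we have $\norm{(D_r-D)w}+\norm{(M_r-M)w}\le C|r|\norm{w}$. Consequently, for smooth $z\in\HH^0$ and $w=\Lambda^rz$,
\begin{equation}\label{commform}
\big|\inner{Qz}{\Lambda^{2r}z}-W(w)\big|\le C|r|\,\norm{w}_V\norm{w}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\langle k\rangle=(1+|k|^2)^{1/2}$ and $\mu=\log(\langle k+l\rangle/\langle k\rangle)$. Since $\langle\cdot\rangle$ is $1$-Lipschitz, $e^{|\mu|}\le1+|l|$ and $|\mu|\le(1+|l|)^2/\langle k\rangle$. Thus
\[
|e^{r\mu}-1|\le|r|(1+|l|)^6\langle k\rangle^{-1}.
\]
The $m$th Fourier coefficient of $(D_r-D)w$ is
\[
\sum_{k+l=m}\mathrm{i}\big(\widehat{\Bb}(l)\cdot k\big)(e^{r\mu}-1)\hat w(k).
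\]
As $\Bb$ is smooth, Young's inequality gives the bound for $D_r$. The bound for $M_r$ follows in the same way. Finally, the adjoint of $D_r$ is $-D_{-r}$, so
\[
\inner{Qz}{\Lambda^{2r}z}=\inner{D_rw}{D_{-r}w}+\inner{M_rw}{w},
\]
and \eqref{commform} follows.
\end{proof}

We also need to know that the three terms in \eqref{reseq} cannot cancel.

\begin{lemma}\label{lem:sector}
There are $\delta,c>0$ such that, if $w\in\HH^1$ and either $\lambda=0$ or $|\arg\lambda|\le\frac\pi2+\delta$, then
\[
\big|\lambda^2\norm{w}^2+\nu\lambda\norm{\nabla w}^2+W(w)\big|\ge c\big(|\lambda|^2\norm{w}^2+|\lambda|\norm{w}_1^2+\norm{w}_V^2\big).
\]
\end{lemma}

\begin{proof}
Put $\alpha=|\lambda|^2\norm{w}^2$, $\beta=\nu|\lambda|\norm{\nabla w}^2$, $\gamma=W(w)$ and $\theta=\arg\lambda$. The left-hand side is
\[
m=|\beta+(\alpha+\gamma)\cos\theta+\mathrm{i}(\alpha-\gamma)\sin\theta|.
\]
By Proposition~\ref{prop:coer} it suffices to show that $\alpha+\beta+\gamma\le Cm$. This is clear if $\lambda=0$ or $|\theta|\le\pi/4$.

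For the remaining case, note that $\gamma\le C\norm{\nabla w}^2$, so $\min(\alpha,\gamma)\le\sqrt{\alpha\gamma}\le K\beta$ for some $K\ge1$. Take $\delta=1/(4K)$. The imaginary part gives $|\alpha-\gamma|\le\sqrt2\,m$, whence $\alpha+\gamma\le\sqrt2\,m+2K\beta$. The real part then gives $\beta\le m+\delta(\alpha+\gamma)\le2m+\beta/2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $\Pi_N$ be the projection onto the frequencies $|k|\le N$. We first take $z\in\Pi_N\HH^0$ to be the solution of the projection of \eqref{reseq} by $\Pi_N$. This finite-dimensional problem is uniquely solvable by Lemma~\ref{lem:sector}. Define
\[
E_r^2=|\lambda|^2\norm{z}_r^2+|\lambda|\norm{z}_{r+1}^2+\norm{\Lambda^rz}_V^2 .
\]
Testing the equation with $\Lambda^{2r}z$ and using Lemmas~\ref{lem:comm} and~\ref{lem:sector}, we obtain
\begin{equation}\label{basic}
E_r^2\le C_0|\inner{\Lambda^rf}{\Lambda^rz}|+C_0\,r\,E_r\norm{z}_r,\qquad0\le r\le4 .
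\end{equation}

Set $\kappa_0=\min\{\frac12,\frac1{2C_0}\}$. Since $\norm{z}_r\le E_r$, the last term in \eqref{basic} can be absorbed when $r=\kappa\le\kappa_0$. This leaves $E_\kappa^2\le2C_0\norm{f}_\kappa\norm{z}_\kappa$, and so
\begin{equation}\label{low}
(1+|\lambda|^2)\norm{z}_\kappa+|\lambda|^{1/2}\norm{z}_{\kappa+1}\le C\norm{f}_\kappa .
\end{equation}

For larger $r$, \eqref{basic} gives only
\begin{equation}\label{crude}
E_r^2\le C|\inner{\Lambda^rf}{\Lambda^rz}|+C\norm{z}_r^2 .
\end{equation}
With $r+1$ in place of $r$, this implies $|\lambda|\norm{z}_{r+2}^2\le C\norm{f}_r\norm{z}_{r+2}+C\norm{z}_{r+1}^2$. Hence
\begin{equation}\label{step}
|\lambda|\norm{z}_{r+2}\le C\norm{f}_r+C|\lambda|^{1/2}\norm{z}_{r+1},\qquad 0\le r\le3.
\end{equation}
Taking $r=\kappa$ and using \eqref{low} proves \eqref{res1}. Taking $r=\kappa+1$ and using \eqref{res1} bounds the second term in \eqref{res2}. For the first term, \eqref{crude} gives $|\lambda|^2\norm{z}_{\kappa+1}\le C\norm{f}_{\kappa+1}+C\norm{z}_{\kappa+1}$, and we apply \eqref{low}.

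All these bounds are uniform in $N$, so a weak limit solves \eqref{reseq} and satisfies them. Uniqueness follows from Lemma~\ref{lem:sector}.
\end{proof}

The operator $\RR(\lambda)$ is holomorphic in $\lambda$, being the inverse of a polynomial family of isomorphisms. We shall also use the case $\lambda=0$ of the argument, in terms of the norm
\[
[w]_r=\norm{w}_r+\norm{Dw}_r+\norm{D^2w}_r .
\]

\begin{cor}\label{cor:static}
Let $0\le r\le\frac32$.
\begin{enumerate}
\item[(i)] If $z\in\HH^{r+2}$, then $[z]_r\le C\norm{Qz}_r+C\norm{z}_r$. The last term can be omitted when $r\le\kappa_0$.
\item[(ii)] If $g\in H^{r+1}$ has zero mean, then $[\nabla\Delta^{-1}g]_r\le C[g]_{r-1}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $L$ be $\Div$ or $\Curl$. Both $[L,D]$ and $[D,[L,D]]$ are first-order operators with smooth coefficients, and $[L,D^2]=2[L,D]D+[D,[L,D]]$. Hence
\begin{equation}\label{divcurl}
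\norm{[L,D]w}_{r-1}\le C\norm{w}_r,\qquad\norm{[L,D^2]w}_{r-1}\le C(\norm{w}_r+\norm{Dw}_r).
\end{equation}
A field $v$ of zero mean satisfies $\norm{v}_r\le C\norm{\Div v}_{r-1}+C\norm{\Curl v}_{r-1}$. Applying this in turn to $w=\nabla\Delta^{-1}g$, to $Dw$ and to $D^2w$, and using \eqref{divcurl}, proves (ii).

For (i) we may assume that $z$ is smooth. The derivation of \eqref{basic} applies with $\lambda=0$ and $f=Qz$. It bounds $\norm{\Lambda^rz}_V$ by the stated right-hand side, and Lemma~\ref{lem:comm} then gives the same bound for $\norm{z}_r+\norm{Dz}_r$. Finally, $\Curl D^2z=\Curl(Mz-Qz)$ and $\Div D^2z=[\Div,D^2]z$, so \eqref{divcurl} bounds $\norm{D^2z}_r$.
\end{proof}

\section{Stability for viscous, non-resistive magnetohydrodynamics}\label{sec:main}

We now prove Theorem~\ref{thm:main} with $s_0=1+\kappa_0$. We use Lagrangian coordinates, as in \cite{LXZ} and \cite{TW}, because the nonlinear terms then lose no derivatives. Theorem~\ref{thm:res} gives bounds for the linear problem on dyadic time intervals, including decay in a slightly weaker norm. Every nonlinear term contains a factor that can be measured in this weaker norm, and this allows us to apply the contraction mapping theorem.

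Let $X=\id+\zeta$ solve $X_t=u\circ X$ with $X(0)=\Phi$, and let $F=\nabla X$. The induction equation and \eqref{data} say that $B\circ X=DX$. Hence $((B\cdot\nabla)B)\circ X=D^2X=\nabla\bar p+D^2\zeta$, and the momentum equation becomes
\begin{equation}\label{lag}
F^{T}\big(\zeta_{tt}-\nu\Delta_\zeta\zeta_t-D^2\zeta-\nabla\bar p\big)+\nabla(p\circ X)=0,\qquad\det F=1 .
\end{equation}
Here $\Delta_\zeta=\Div\big((\operatorname{adj}F)(\operatorname{adj}F)^T\nabla\,\cdot\,\big)$ acts on each component, and the adjugate $\operatorname{adj}F$ is affine in $\nabla\zeta$. Since $F^T\nabla\bar p=\nabla(\bar p+\zeta\cdot\nabla\bar p)-M\zeta$, the first equation in \eqref{lag} is equivalent to
\[
\PP(\zeta_{tt}-\nu\Delta\zeta_t)+Q\zeta=\PP\NN(\zeta),
\]
where
\[
\NN(\zeta)=(\nabla\zeta)^T(D^2\zeta-\zeta_{tt})+\nu(F^T\Delta_\zeta-\Delta)\zeta_t .
\]

With $\{a,b\}=\partial_1a\,\partial_2b-\partial_2a\,\partial_1b$, the constraint $\det F=1$ reads $\Div\zeta=-\{\zeta_1,\zeta_2\}$. So, setting $\GG(\zeta,\zeta')=-\nabla\Delta^{-1}\{\zeta_1,\zeta_2'\}$, we must solve
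\begin{equation}\label{system}
\zeta=z+\GG(\zeta,\zeta),\qquad z_{tt}-\nu\Delta z_t+Qz=\PP\NN(\zeta)-Q\GG(\zeta,\zeta),
\end{equation}
with $z$ divergence-free. The maps $\NN$ and $\GG$ commute with the reflections, and so preserve $\Ss$.

Let $\kappa=s-1$ and $\rho=\kappa/2$. To prove \eqref{decay} we use the set of indices $\mathcal I=\{\rho,\kappa\}$, and to prove \eqref{current} we use $\mathcal I=\{\rho,\kappa,\kappa+1\}$. Let $\bar r=\max\mathcal I$. For $T\in\{1,2,4,\dots\}$ put $I_T=[T-1,2T-1]$ and
\begin{align*}
|\zeta|_{r,T}&=\sup_{I_T}\norm{\zeta}_{r+2}+T^{1/2}\Big(\int_{I_T}\big(\norm{\zeta_{tt}}_r^2+\norm{\zeta_t}_{r+2}^2+[\zeta]_r^2\big)\,\rd t\Big)^{1/2},\\
|f|^*_{r,T}&=T^{1/2}\norm{f}_{L^2(I_T;H^r)} .
\end{align*}
Let $\XX$ and $\YY$ be the Banach spaces of $\Ss$-valued functions
\[
\zeta\in H^1_{\mathrm{loc}}([0,\infty);H^{\bar r+2})\cap H^2_{\mathrm{loc}}([0,\infty);H^{\bar r}),\qquad f\in L^2_{\mathrm{loc}}([0,\infty);H^{\bar r}),
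\]
with finite norms
\[
\norm{\zeta}_\XX=\max_{r\in\mathcal I}\sup_TT^{(\kappa-r)/2}|\zeta|_{r,T},\qquad
\norm{f}_\YY=\max_{r\in\mathcal I}\sup_TT^{(\rho+\kappa-r)/2}|f|^*_{r,T}.
\]
In particular,
\begin{equation}\label{gain}
|\zeta|_{\rho,T}\le T^{-\rho/2}\norm{\zeta}_\XX .
\end{equation}

\begin{prop}\label{prop:lin}
Let $f\in\YY$ be divergence-free, and let $z_0\in\HH^{\bar r+2}$ and $z_1\in\HH^{\bar r+1}$. Then the problem
\[
z_{tt}-\nu\Delta z_t+Qz=f,\qquad z(0)=z_0,\qquad z_t(0)=z_1
\]
has a unique divergence-free solution in $\XX$, and
\[
\norm{z}_\XX\le C\big(\norm{f}_\YY+\norm{z_0}_{\bar r+2}+\norm{z_1}_{\bar r+1}\big).
\]
\end{prop}

\begin{proof}
When $f=0$, the energy $\norm{z_t}^2+W(z)$ does not increase. This gives uniqueness, and shows that $z(t)$ depends only on the values of $f$ before time $t$. We may therefore assume that $f$ has compact support in time, as long as our bounds do not depend on the support.

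Let $\eta$ be a smooth function that equals $1$ near $t=0$ and vanishes for $t\ge\frac12$. By the standard $L^2$ estimate for the heat equation, the function
\[
\eta(t)\Big(z_0+\int_0^te^{\nu\tau\Delta}z_1\,\rd\tau\Big)
\]
and its residual are bounded in $\XX$ and $\YY$ respectively by the norms of the data. Subtracting it, we may assume that $z_0=z_1=0$.

Define $z$ through its Laplace transform, $\tilde z(\lambda)=\RR(\lambda)\tilde f(\lambda)$ for $\operatorname{Re}\lambda>0$. By Theorem~\ref{thm:res} and the Paley--Wiener theorem, $z$ solves the problem. Let $\iota_r=1$ if $r=\kappa+1$, and $\iota_r=0$ otherwise. Plancherel's theorem on the line $\operatorname{Re}\lambda=1/T$, where $|\lambda|^{-1/2}\le T^{1/2}$, gives for $r\in\mathcal I$
\begin{multline}\label{maxreg}
\norm{z_{tt}}_{L^2(0,2T;H^r)}+\norm{z_t}_{L^2(0,2T;H^{r+2})}\\
\le C\norm{f}_{L^2(0,\infty;H^r)}+C\iota_rT^{1/2}\norm{f}_{L^2(0,\infty;H^\kappa)} .
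\end{multline}

We also need bounds on the kernel. For $r\in\mathcal I$ and $\lambda$ in the sector,
\[
|\lambda|\,\norm{\RR(\lambda)g}_{r+2}\le C|\lambda|^{(\kappa-r)/2}\norm{g}_\kappa+C\iota_r\norm{g}_r .
\]
For $r=\kappa$ this is \eqref{res1}, and for $r=\kappa+1$ it is \eqref{res2}. For $r=\rho$ it follows from \eqref{res1} by interpolating between $H^\kappa$ and $H^{\kappa+2}$.

A function that is holomorphic and $O(1/|\lambda|)$ in a sector of half-angle larger than $\pi/2$ is the Laplace transform of its contour integral \citep[Theorem~2.6.1]{ABHN}. Thus $z(t)=\int_0^tG(t-t')f(t')\,\rd t'$, where
\[
G(t)=\frac1{2\pi\mathrm{i}}\int_{\Gamma_t}e^{\lambda t}\RR(\lambda)\,\rd\lambda
\]
and $\Gamma_t$ is the boundary of $\{|\lambda|\ge1/t,\ |\arg\lambda|\le\frac\pi2+\delta\}$. Each time derivative brings down a factor $\lambda$, so for $j=0,1,2$,
\begin{equation}\label{kernel}
\norm{\partial_t^jG(t)g}_{r+2}\le Ct^{-j}\big(t^{(r-\kappa)/2}\norm{g}_\kappa+\iota_r\norm{g}_r\big).
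\end{equation}

Fix $T$, and suppose that $\norm{f}_\YY\le1$. Let $f'$ be the restriction of $f$ to the intervals $I_{T'}$ with $T'\le T/4$, and let $f''$ be its restriction to $I_{T/2}\cup I_T$ (to $I_1$ if $T=1$). On $I_T$ we have $z=z'+z''$, where $z'$ and $z''$ are the corresponding solutions.

Since $\norm{f}_{L^1(I_{T'};H^r)}\le|f|^*_{r,T'}$, summing geometric series gives
\[
\int\norm{f'}_\kappa\,\rd t\le C,\qquad\iota_r\int\norm{f'}_{r}\,\rd t\le CT^{1/2}.
\]
If $t\in I_T$ and $t'$ lies in the support of $f'$, then $T/2\le t-t'\le2T$. So \eqref{kernel} gives $\norm{\partial_t^jz'}_{r+2}\le CT^{-j+(r-\kappa)/2}$ on $I_T$.

To $z''$ we apply \eqref{maxreg}, together with the bound
\[
\sup_{I_T}\norm{z''}_{r+2}\le(2T)^{1/2}\norm{z''_t}_{L^2(0,2T;H^{r+2})}.
\]
It follows that all the terms in $|z|_{r,T}$, except the one involving $[z]_r$, are at most $CT^{(r-\kappa)/2}$.

For the remaining term we use Corollary~\ref{cor:static}(i), with $Qz=f-z_{tt}+\nu\Delta z_t$. This settles $r=\rho$ and $r=\kappa$. When $r=\kappa+1$ we must also bound $T^{1/2}\norm{z}_{L^2(I_T;H^{\kappa+1})}$ by $CT^{1/2}$, and indeed
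\[
\int_{I_T}\norm{z}_{\kappa+1}^2\,\rd t\le\int_{I_T}\norm{z}_\kappa\norm{z}_{\kappa+2}\,\rd t\le|z|_{\kappa,T}^2\le C .\qedhere
\]
\end{proof}

The nonlinear terms require two lemmas. The first is a product estimate, which we prove by splitting frequencies as in the proof of Theorem~1.2 of \cite{FMRR}.

\begin{lemma}\label{lem:prod}
For $r\in\mathcal I$,
\begin{align}
\norm{ah}_r&\le C\big(\norm{a}_{\rho+1}\norm{h}_r+\norm{a}_{r+1}\norm{h}_\rho\big),\label{P1}\\
\norm{ab}_{r+1}&\le C\big(\norm{a}_{\rho+1}\norm{b}_{r+1}+\norm{a}_{r+1}\norm{b}_{\rho+1}\big),\label{P2}\\
\norm{\{a,b\}}_{r-1}&\le C\big(\norm{a}_r\norm{b}_{\rho+2}+\norm{a}_\rho\norm{b}_{r+2}\big),\label{P3}\\
\norm{\{a,b\}}_{r-1}&\le C\big(\norm{a}_{\rho+1}\norm{b}_{r+1}+\norm{a}_{r+1}\norm{b}_{\rho+1}\big).\label{P4}
\end{align}
\end{lemma}

\begin{proof}
In the sum $\widehat{ah}(k)=\sum_l\hat a(k-l)\hat h(l)$, we have $\langle k\rangle^r\le C\langle l\rangle^r$ where $|l|\ge|k-l|$. Elsewhere we have $\langle k\rangle^r\le C\langle k-l\rangle^{r+1}\langle l\rangle^{-1}$. By Young's inequality,
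\[
\norm{ah}_r\le C\norm{\hat a}_{\ell^1}\norm{h}_r+C\norm{a}_{r+1}\norm{\langle l\rangle^{-1}\hat h}_{\ell^1}.
\]
This gives \eqref{P1}, because $\langle l\rangle^{-1-\rho}\in\ell^2(\mathbb{Z}^2)$. Then \eqref{P2} follows by the product rule. Finally, $\{a,b\}=-\Div(a\nabla^\perp b)$. Applying \eqref{P1} to $a\nabla^\perp b$, with the two factors in either order, gives \eqref{P3} and \eqref{P4}.
\end{proof}

\begin{lemma}\label{lem:trace}
For $\zeta\in\XX$ and $r\in\mathcal I$,
\[
\sup_{I_T}\big(\norm{\zeta}_{r+1}+\norm{D\zeta}_{r+1}+\norm{\zeta_t}_{r+1}\big)\le CT^{-1/2}|\zeta|_{r,T}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:comm}, $D_{-r-2}-D_r$ is bounded on $L^2$. Hence
\[
|\inner{\Lambda^{r+1}D\zeta}{\Lambda^{r+1}Dw}|=|\inner{D_{-r-2}\Lambda^rD\zeta}{\Lambda^{r+2}w}|\le C[\zeta]_r\norm{w}_{r+2}.
\]
Let $y=\norm{\zeta}_{r+1}^2+\norm{D\zeta}_{r+1}^2+\norm{\zeta_t}_{r+1}^2$. Taking $w=\zeta$ and then $w=\zeta_t$, we find that
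\[
y\le C[\zeta]_r\norm{\zeta}_{r+2}+\norm{\zeta_t}_{r+2}^2,\qquad
|y'|\le C\big([\zeta]_r+\norm{\zeta_{tt}}_r\big)\norm{\zeta_t}_{r+2}.
\]
As $I_T$ has length $T$, it follows that
\[
\sup_{I_T}y\le \frac1T\int_{I_T}y\,\rd t+\int_{I_T}|y'|\,\rd t\le \frac CT|\zeta|_{r,T}^2 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:nonlin}
The map $\NN$ is a finite sum of terms $\mathcal M(\zeta,\dots,\zeta)$, where each $\mathcal M\colon\XX^m\to\YY$ is bounded and multilinear, with $2\le m\le4$. The bilinear maps $\GG\colon\XX^2\to\XX$ and $Q\GG\colon\XX^2\to\YY$ are bounded.
\end{prop}

\begin{proof}
By \eqref{gain}, it suffices to prove that, for $r\in\mathcal I$,
\begin{align}
|\mathcal M(\zeta^1,\dots,\zeta^m)|^*_{r,T}&\le C\sum_i|\zeta^i|_{r,T}\prod_{j\ne i}|\zeta^j|_{\rho,T},\label{tameN}\\
|\GG(\zeta,\zeta')|_{r,T}&\le C\big(|\zeta|_{r,T}|\zeta'|_{\rho,T}+|\zeta|_{\rho,T}|\zeta'|_{r,T}\big).\label{tameG}
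\end{align}
Indeed, each factor with index $\rho$ supplies the power $T^{-\rho/2}$ required in the norm of $\YY$, and $|Qw|^*_{r,T}\le C|w|_{r,T}$.

For the term $(\nabla\zeta)^T(D^2\zeta-\zeta_{tt})$, estimate \eqref{tameN} follows from \eqref{P1}, with $\nabla\zeta$ measured in $L^\infty$ in time and the other factor in $L^2$. The viscous terms have the form $\Div(A\nabla\zeta_t)$ or $(\nabla\zeta)^T\Div(A\nabla\zeta_t)$, where $A$ is a monomial in $\nabla\zeta$ of degree at most two, and of degree at least one in the first form. They are handled in the same way, using \eqref{P2} and then \eqref{P1}.

For \eqref{tameG}, write $a=\zeta_1$, $b=\zeta_2'$ and $g=\{a,b\}$. By Corollary~\ref{cor:static}(ii), we need to bound $\norm{g}_{r+1}$ in $L^\infty(I_T)$, and $T^{1/2}$ times each of
\[
\norm{g_t}_{r+1},\qquad\norm{g_{tt}}_{r-1},\qquad\norm{D^jg}_{r-1}\quad(j=0,1,2)
\]
in $L^2(I_T)$. The terms $\norm{g}_{r+1}$ and $\norm{g_t}_{r+1}$ are controlled by \eqref{P2}.

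For the rest, note that $D=\{\pb,\cdot\}$. By the Jacobi identity, both $\partial=\partial_t$ and $\partial=D$ satisfy
\[
\partial g=\{\partial a,b\}+\{a,\partial b\},\qquad
\partial^2g=\{\partial^2a,b\}+2\{\partial a,\partial b\}+\{a,\partial^2b\}.
\]
In the brackets where at least one entry is undifferentiated, we apply \eqref{P3} and measure that entry in $L^\infty$ in time. This leaves $\{\partial a,\partial b\}$. By \eqref{P4} and Lemma~\ref{lem:trace}, its $H^{r-1}$ norm is at most $T^{-1}$ times the right-hand side of \eqref{tameG}, throughout $I_T$. Taking the $L^2(I_T)$ norm and multiplying by $T^{1/2}$ gives the required bound.
\end{proof}

We shall use one standard fact about changes of variables; see \cite{IKT}. If $\sigma>2$ and $\norm{\zeta}_\sigma$ is small, then $X=\id+\zeta$ is a $C^1$ diffeomorphism. Moreover, for $0\le r\le\sigma$, composition with $X^{\pm1}$ is bounded on $H^r$ uniformly in $\zeta$, and the maps $(h,\zeta)\mapsto h\circ X^{\pm1}$ are continuous from $H^r\times H^\sigma$ to $H^r$.

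\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $v_0=u_0\circ\Phi$, and let $e$ denote $\eps$ or $\eps'$ according to the choice of $\mathcal I$. Then $\norm{\zeta_0}_{\bar r+2}+\norm{v_0}_{\bar r+1}\le Ce$. Given a real $\zeta\in\XX$, let $z$ solve the second equation in \eqref{system} with $z(0)=\PP\zeta_0$ and $z_t(0)=\PP v_0$, and set $\mathcal T(\zeta)=z+\GG(\zeta,\zeta)$.

By Propositions~\ref{prop:lin} and~\ref{prop:nonlin}, $\mathcal T$ is the sum of an element of $\XX$ of norm at most $C_1e$ and finitely many bounded multilinear terms of degree at least two. For small $e$ it is therefore a contraction of the ball of radius $2C_1e$. Its fixed point $\zeta$ solves \eqref{system}.

We check the initial values. Since $\det\nabla\Phi=1$, both $\zeta_0$ and $\zeta(0)$ solve
\[
w=\PP\zeta_0+\GG(w,w).
\]
Next, $\Div v_0+\{v_{0,1},\zeta_{0,2}\}+\{\zeta_{0,1},v_{0,2}\}=(\Div u_0)\circ\Phi=0$. So, once we know that $\zeta(0)=\zeta_0$, both $v_0$ and $\zeta_t(0)$ solve
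\[
w=\PP v_0+\GG(w,\zeta_0)+\GG(\zeta_0,w).
\]
By \eqref{P1},
\[
\norm{\GG(w,w')}_{\kappa+1}+\norm{\GG(w',w)}_{\kappa+1}\le C\norm{w}_{\kappa+1}\norm{w'}_{\kappa+2}.
\]
Subtracting the equations and using the smallness of $e$, we get $\zeta(0)=\zeta_0$ and then $\zeta_t(0)=v_0$.

The map $X=\id+\zeta$ is an area-preserving diffeomorphism at each time, and \eqref{lag} holds. Hence $u=\zeta_t\circ X^{-1}$ and $B=(DX)\circ X^{-1}$ solve \eqref{MHD}, with the stated data, parities and regularity. Moreover,
\begin{equation}\label{Bdiff}
(B-\Bb)\circ X=D\zeta-\Big(\int_0^1\nabla\Bb(\id+\sigma\zeta)\,\rd\sigma\Big)\zeta ,
\end{equation}
and the matrix in brackets is bounded in $H^2\cap W^{1,\infty}$. So Lemma~\ref{lem:trace}, with $r=\kappa$, gives the first estimate in \eqref{decay}. The second follows by summing
\[
\int_{I_T}\norm{\nabla u}_{L^\infty}\,\rd t\le C\int_{I_T}\norm{\zeta_t}_{\rho+2}\,\rd t\le C|\zeta|_{\rho,T}\le C\eps T^{-\rho/2}
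\]
over $T$.

For uniqueness we use the $L^2$ estimate from the proof of Proposition~3.2 of \cite{FMRR}. If $(v,b)$ is the difference between $(u,B)$ and a second solution in the stated class, then
\begin{multline*}
\frac{\rd}{\rd t}\big(\norm{v}^2+\norm{b}^2\big)+2\nu\norm{\nabla v}^2\\
\le C\norm{\nabla u}_{L^\infty}\big(\norm{v}^2+\norm{b}^2\big)+C\norm{\,|\nabla B|\,v}\,\norm{b}.
\end{multline*}
In two dimensions $\norm{\,|\nabla B|\,v}\le C\norm{B}_s\norm{v}_1$, so Gronwall's inequality gives $v=b=0$. In particular, the two choices of $\mathcal I$ produce the same solution.

Finally, suppose that $\kappa+1\in\mathcal I$. On $I_T$, Lemma~\ref{lem:trace} gives $\norm{D\zeta}_{\kappa+1}\le C\eps'T^{-1/2}$ and $\norm{D\zeta}_{\kappa+2}\le C\eps'$. By interpolation and \eqref{gain},
\[
\norm{D\zeta}_{\rho+2}+\norm{\zeta}_{\rho+2}\le C\eps'T^{-\rho/2}.
\]
Since $H^{\rho+2}\subset W^{1,\infty}$ and $\rho/2=(s-1)/4$, estimate \eqref{current} follows from \eqref{Bdiff} and the chain rule.
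\end{proof}

\section{Stability for the model without inertia}\label{sec:stokes}

In magnetic relaxation it is common to replace the momentum equation by the Stokes equation. This gives the system
\begin{equation}\label{Stokes}
\begin{gathered}
-\nu\Delta u+\nabla p=(B\cdot\nabla)B,\qquad\partial_tB+(u\cdot\nabla)B=(B\cdot\nabla)u,\\
\Div u=\Div B=0,
\end{gathered}
\end{equation}
whose local theory is in Section~4 of \cite{FMRR}. We keep the same boundary conditions.

\begin{thm}\label{thm:stokes}
There is $s_0>1$ such that the following holds for $1<s\le s_0$. If $B_0$ is given by \eqref{data} and $\eps=\norm{\zeta_0}_{s+1}$ is sufficiently small, then \eqref{Stokes} has a unique solution with $B\in C([0,\infty);H^s)$, and
\[
\norm{u(t)}_{s+1}+\norm{B(t)-\Bb}_s\le\frac{C\eps}{(1+t)^{1/2}},\qquad\int_0^\infty\norm{\nabla u}_{L^\infty}\,\rd t\le C\eps .
\]
If $\eps'=\norm{\zeta_0}_{s+2}$ is sufficiently small, then \eqref{current} holds as well.
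\end{thm}

\begin{proof}
Delete $\zeta_{tt}$ from \eqref{lag}, from $\NN$ and from the definition of $\XX$, and delete $\lambda^2z$ from \eqref{reseq}. Lemma~\ref{lem:sector} then holds with $\alpha=0$, by the same proof. So Theorem~\ref{thm:res} holds without the terms containing $|\lambda|^2$.

The proof of Proposition~\ref{prop:lin} now applies to $-\nu\Delta z_t+Qz=f$, with $\eta(t)z_0$ as the function that removes the initial data. Lemma~\ref{lem:trace} holds without the term $\norm{\zeta_t}_{r+1}$. In Proposition~\ref{prop:nonlin} that term was used only to estimate $g_{tt}$, which no longer appears. The fixed point argument therefore gives a solution, together with the bounds on $B$ and on $\int\norm{\nabla u}_{L^\infty}\,\rd t$.

Since $(\Bb\cdot\nabla)\Bb$ is a gradient, the Stokes equation gives
\[
\norm{u}_{s+1}\le C\norm{B\otimes B-\Bb\otimes\Bb}_s\le C\norm{B-\Bb}_s .
\]
For the difference $(v,b)$ of two solutions it gives $\norm{v}_1\le C\norm{b}$. Uniqueness then follows from the $L^2$ estimate for $b$, as before.
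\end{proof}

\section{Conclusion}

The explicit form of $\Bb$ was used in our proofs only to establish Proposition~\ref{prop:coer}. Theorems~\ref{thm:main}, \ref{thm:res} and~\ref{thm:stokes} therefore hold for every smooth equilibrium with the same parities for which $W(w)\ge c\norm{w}^2$ on $\HH^1$. In this setting the strict energy principle implies nonlinear asymptotic stability, whatever nulls and separatrices the field has.

Some hypothesis like \eqref{data} is needed for the conclusion. Suppose that a solution satisfies $\int_0^\infty\norm{\nabla u}_{L^\infty}\,\rd t<\infty$ and that $B(t)\to\Bb$ uniformly. Then its flow converges in $C^1$ to an area-preserving diffeomorphism $Y$, and $\Bb\circ Y=(B_0\cdot\nabla)Y$. So $B_0$ is a rearrangement of $\Bb$.

We have not treated perturbations that change the distribution of flux, for which current sheets are expected, or no-slip walls. Nor does the argument reach three-dimensional nulls, since it would then need \eqref{res1} for some $\kappa>\frac12$.

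\appendix
\section{Failure of Theorem~\ref{thm:res} for $\kappa=1$}\label{app}

We show that there is no constant $C$ such that
\begin{equation}\label{false}
\norm{\RR(\lambda)f}_1\le C\norm{f}_1\qquad\text{for all }f\in\HH^1,\ 0<\lambda\le1 .
\end{equation}
By interpolation with the case $\kappa=0$, it follows that \eqref{res1} fails for every $\kappa\ge1$.

Suppose that \eqref{false} holds. For real $\lambda$ the operator $L_\lambda=\lambda^2-\nu\lambda\Delta+Q$ is symmetric. So, for smooth $w\in\HH^0$ and $f=\Lambda^{-2}w$,
\[
\norm{w}_{-1}^2=\inner{L_\lambda w}{\RR(\lambda)f}\le C\norm{L_\lambda w}_{-1}\norm{w}_{-1}.
\]
Letting $\lambda\to0$ gives $\norm{w}_{-1}\le C\norm{Qw}_{-1}$.

Write $w=\nabla^\perp\chi$ and $\varphi=D\chi$. By \eqref{Qform}, $\Curl Qw=-D(\Delta+2)\varphi$. Since $[D,\Delta]$ has order two, we conclude that
\begin{equation}\label{false2}
\norm{\chi}\le C\norm{D(\Delta+2)\varphi}_{-2}\le C\big(\norm{D\chi}+\norm{D^2\chi}\big)
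\end{equation}
for every smooth $\chi$ that is odd in each variable.

Let $\theta$ be smooth and odd in each variable, with $\theta=\pm1$ near each of the four X-points of $\Bb$ in $\T^2$. Let $g\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. For small $h>0$, take
\[
\chi=g(\pb/h)\,\theta .
\]
Since $D\pb=0$, we have $D^j\chi=g(\pb/h)D^j\theta$. For $j=1,2$ this function is bounded, and it is supported in the part of $\{|\pb|\le2h\}$ that lies outside fixed neighbourhoods of the X-points. That set has area $O(h)$, so the right-hand side of \eqref{false2} is $O(h^{1/2})$.

Near the centre of $\Omega$, on the other hand, $|\pb|\le|x_1-\frac\pi2|\,|x_2-\frac\pi2|$. Hence $|\chi|=1$ on a set of area at least $ch\log(1/h)$, and the left-hand side of \eqref{false2} is at least $c\,(h\log(1/h))^{1/2}$. Letting $h\to0$ gives a contradiction.

\end{document}
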